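\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{question*}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}

\begin{document}

\title{Prescribed angles in sets of dimension greater than $d/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $d\notin\{3,5,7\}$, every Borel subset of $\R^d$ of Hausdorff dimension greater than $d/2$ contains every angle in $(0,\pi)$, and all the angles can be found at one vertex. The threshold is sharp by an example of M\'ath\'e. In the three remaining dimensions we obtain $(d+1)/2$. The previous threshold for a general angle was $d-1$, due to Harangi, Keleti, Kiss, Maga, M\'ath\'e, Mattila and Strenner.
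\end{abstract}

\maketitle

\section{Introduction}

Which Hausdorff dimension forces a subset of $\R^d$ to contain a given angle? This problem was raised by Keleti and first studied in \cite{HKK}. For $E\subset\R^d$ and $x\in E$, put
\[
\cA_x(E):=\{\angle yxz:\ y,z\in E\setminus\{x\},\ y\neq z\},\qquad \cA(E):=\bigcup_{x\in E}\cA_x(E).
\]
M\'ath\'e \cite{Mathe} constructed a compact set of dimension $d/2$ with no right angle, and asked the following.

\begin{question*}[{\cite[Question 9.2]{Mathe}}]
Is there a constant $C$ such that every Borel set $E\subset\R^d$ of dimension $d/2+C$ contains every angle in $(0,\pi)$?
\end{question*}

We answer this question, and find the exact threshold in all but three dimensions.

\begin{theorem}\label{main}
Let $d\ge2$, $d\notin\{3,5,7\}$, and let $E\subset\R^d$ be a Borel set. Then
\[
\dim_H(E)>\frac d2\ \Rightarrow\ (0,\pi)\subset\cA(E).
\]
\end{theorem}

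The known sufficient thresholds for a prescribed angle $\alpha$ were
\[
\begin{cases}
d-1, & \text{any }\alpha,\\
\lceil d/2\rceil, & \alpha=\pi/2.
\end{cases}
\]
Both are proved in \cite{HKK} by slicing, and the first is sharp for $\alpha=0,\pi$. For a general angle it was open whether $cd$ suffices for some $c<1$ \cite[Question 9.1]{Mathe}. The set $\cA(E)$ is known to have positive measure above dimension $(d+1)/2$ \cite{IMP} and above $d/2$ \cite{IP}. Results of that type, like the recently announced solution of Falconer's distance problem \cite{OpenAI,Inami}, do not produce any particular value.

Theorem \ref{main} follows from a pinned statement, which covers all dimensions.

\begin{theorem}\label{pinned}
Let $d\ge 2$. Put $s_d=(d+1)/2$ if $d\in\{3,5,7\}$, and $s_d=d/2$ otherwise. Every Borel set $E\subset\R^d$ with $\dim_H(E)>s_d$ has a point $x$ with $(0,\pi)\subset\cA_x(E)$.
\end{theorem}

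Two things are left open. We do not reach $d/2$ for $d=3,5,7$. Also, while $d/2$ is sharp for containing all angles, we do not know that it is sharp for an individual $\alpha\ne\pi/2$.

\subsection*{Old and new ideas}
An angle at $x$ is a distance between two points of the radial projection of $E$ from $x$. On $S^{d-1}$, the distance measure has a continuous density above dimension $d/2$, as in Mattila--Sj\"olin \cite{MS}. So we want radial projections that keep the dimension of $E$. For this we use the key idea of Du, Ou, Ren and Zhang \cite{DORZ}. After heavy plates are removed, Ren's theorem \cite{Ren}, which extends \cite{OSW}, gives the optimal bound for tubes. If the plates cannot be removed, the measure is flat and the problem becomes lower dimensional.

A continuous density may still vanish at $\alpha$. To exclude this we shrink one leg of the angle and pass to tangent measures. These may be nearly flat, so their heavy plates cannot be discarded. We sort the plates by thickness instead. In odd dimensions a plate of thickness $\beta$ costs a factor $\beta^{-1/2}$ in Ren's theorem, and the curvature of a circular cone repays exactly this factor.

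In the limit the two legs are independent, and Plancherel's theorem gives a positive lower bound for the density at $\alpha$. A related use of positivity appears in \cite{GIM}. The difficulty is that the lower bound might come entirely from the bad pairs that were thrown away. We therefore blow up once more, to an ergodic CP-distribution \cite{Fur,HS}. Its heavy directions either form a countable set or fill a great circle. The proof of this is modelled on Wu's theorem on planar projections \cite{Wu}. Away from the heavy directions we use a version of Liu's $L^2$ ball inflation \cite{Liu}. A countable set of directions can be avoided without losing positivity, and a great circle produces the angle directly.

\subsection*{Outline of the paper}
Section \ref{sec:main} states five propositions and deduces Theorem \ref{pinned}. Section \ref{sec:radial} concerns radial projections, and Section \ref{sec:good} constructs the good measures. Section \ref{sec:reg} treats the ergodic blow-up and Section \ref{sec:pos} proves positivity. The right angle, whose cone has no curvature, is handled in Section \ref{sec:right}.

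\subsection*{Notations}
We write $S=S^{d-1}$ and $\bar u=u/|u|$. For a subspace $V$, $P_V$ is the orthogonal projection, $S(V)=S\cap V$, and
\[
N_c(V)=\{\omega\in S:|P_V\omega|>|c|\}.
\]
An $(r,k)$-plate is the $r$-neighborhood of an affine $k$-plane in a fixed large ball, and a $\delta$-tube is a $(\delta,1)$-plate. For a set $A$ of pairs, $A|_x=\{z:(x,z)\in A\}$. Logarithms are to base $2$, and $N$ in a decay estimate is arbitrarily large.

Put $\|\mu\|_s=\sup_{x,r}r^{-s}|\mu|(B(x,r))$, and call $\mu$ \emph{$s$-Frostman} if this is finite. Then
\begin{equation}\label{energy}
\int_{|\xi|\le R}|\widehat\mu|^2\,d\xi\lesssim R^{d-s}\|\mu\|_s\,|\mu|(\R^d).
\end{equation}
Fix even Littlewood--Paley kernels $\psi_j$ on $\R$ with $\sum_{j\ge0}\widehat{\psi_j}=1$ and $\psi_j=2^j\psi(2^j\cdot)$ for $j\ge1$, where $\widehat\psi$ is supported in $\{1/2\le|u|\le2\}$.

\section{Main estimates}\label{sec:main}

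From now on $d\ge4$, $d\notin\{5,7\}$, $m=\lfloor d/2\rfloor$ and $k=m+1$. Fix $d/2<t<t'<k$ and a compact interval $I\subset(-1,1)\setminus\{0\}$. Constants may depend on these.

Let $\cF$ be the class of nonzero compactly supported measures on $\R^d$ that are $s$-Frostman for some $s\in(t',k)$. For $\mu\in\cF$ define finite measures on $S$ by
\[
\int g\,d\nu^x_\mu=\int g(\overline{z-x})\,|z-x|^{-d/2}\,d\mu(z),\qquad \sigma_\mu=\int\nu^x_\mu\,d\mu(x).
\]
We write $\mu_n\to\mu'$ if $\mu_n$ converges weakly to $\mu'\ne0$, the supports lie in a fixed ball, and $\sup_n\|\mu_n\|_s<\infty$ for some $s\in(t',k)$. Pairs with $|x-z|\le r$ contribute $O(r^{s-d/2})$ to $\sigma_{\mu_n}$, so in this case $\sigma_{\mu_n}$ converges weakly to $\sigma_{\mu'}$.

A measure $\theta$ on $S$ is \emph{diffuse} if it vanishes on sets of dimension at most $t'$. It is then the increasing limit of the $t$-Frostman measures
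\[
\theta^{(i)}=\theta|_{\{\omega:\ \theta(B(\omega,r))\le ir^t\text{ for all }r\}},\qquad \|\theta^{(i)}\|_t\le 2^ti.
\]

\begin{prop}\label{p:diffuse}
If $\mu\in\cF$ gives no mass to any $k$-plane, then $\nu^x_\mu$ is diffuse for $\mu$-a.e.\ $x$. Hence $\sigma_\mu$ is diffuse.
\end{prop}

Put $\gamma_0=(t-d/2)/4$ and $F_j^{\theta,\tau}(\omega)=\int\psi_j(\omega\cdot\omega'-\tau)\,d\theta(\omega')$. A measure $\nu$ on $S$ is \emph{good} if
\[
[\nu]:=\nu(S)+\sup\Big\{2^{\gamma_0j}\int|F_j^{\theta,\tau}|\,d\nu:\ j\ge0,\ \tau\in I,\ \|\theta\|_t\le1\Big\}<\infty.
\]
This quantity is convex, monotone and weakly lower semicontinuous in $\nu$.

\begin{prop}\label{p:good}
\textup{(a)} Every $t$-Frostman measure on $S$ is good. So is surface measure on $S(V)$ when $\dim V=k$.

\textup{(b)} Let $\mu_n\to\mu'$ and $\eps>0$. There are $M<\infty$ and Borel families $\nu^x_{n,g}\le\nu^x_{\mu_n}$ such that, for all $n$,
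\[
\sup_x\,[\nu^x_{n,g}]\le M,\qquad \int(\nu^x_{\mu_n}-\nu^x_{n,g})(S)\,d\mu_n(x)\le\eps.
\]
\end{prop}

\begin{prop}\label{p:reg}
Let $\mu\in\cF$. There are homothetic copies $\mu_n$ of measures absolutely continuous with respect to $\mu$, a limit $\mu_n\to\mu'$, a nonzero $\mu^*\le\mu'$, and a compact set $Z\subset\spt\sigma_{\mu^*}$, with the following properties.

\textup{(a)} $\dim_HZ\le t'$, and $Z$ is countable or contains a great circle.

\textup{(b)} Each point of $S\setminus Z$ has a neighborhood $\Omega$ such that, for every nonnegative $\chi\in C_c^\infty(\Omega)$, the measure $\chi\sigma_{\mu^*}$ is $t$-Frostman. Its image under $\omega\mapsto e\cdot\omega$ has a density $f_\chi(e,\tau)$ on $I$ that is jointly continuous in $(e,\tau)\in S\times I$.
\end{prop}

Write $\Lambda_c^\delta(\theta,\nu)=\delta^{-1}(\theta\times\nu)\{|\omega\cdot\omega'-c|\le\delta\}$.

\begin{prop}\label{p:pos}
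Let $\mu\in\cF$, $|c|<1$, and let $Z\subset S$ be countable and compact. Then there is a compact set $K\subset S\setminus Z$ with $\limsup_{\delta\to0}\Lambda_c^\delta(\sigma_\mu|_K,\sigma_\mu)>0$.
\end{prop}

\begin{prop}\label{p:right}
Let $\mu_n\to\mu'$. Let $\theta_{n,x}$ be Borel families of measures on $S$, with $\|\theta_{n,x}\|_t$ bounded, that converge weakly to $\theta\ne0$ uniformly in $x\in\spt\mu_n$. For large $n$, the pairs $(x,e)$ such that $x+e^\perp$ meets $\spt\mu_n\setminus\{x\}$ have positive measure for $d\theta_{n,x}(e)\,d\mu_n(x)$.
\end{prop}

Suppose that $\theta$ is $t$-Frostman and $\nu$ is good. The image of $\theta\times\nu$ under the dot product then has the density
\[
h_{\theta,\nu}(\tau)=\sum_j\int F_j^{\theta,\tau}\,d\nu
\]
on the interior of $I$. The series converges uniformly. So $h_{\theta,\nu}(\tau)$ is jointly continuous in $(\theta,\nu,\tau)$ on the weakly compact sets where $\|\theta\|_t$ and $[\nu]$ are bounded.

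For arbitrary finite $\theta,\nu$ and $c$ interior to $I$, we say that $(\theta,\nu)$ \emph{misses} $c$ if $h_{\theta',\nu'}(c)=0$ for all $t$-Frostman $\theta'\le\theta$ and all good $\nu'\le\nu$. Approximation from below, with the continuity of $h$, gives two rules.
\begin{itemize}
\item[(M1)] Missing $c$ is preserved when either measure is replaced by one absolutely continuous with respect to it. It is also preserved under increasing limits.
\item[(M2)] If $\theta$ is diffuse and $(\theta,\nu)$ misses $c$, then $(\nu,\theta)$ misses $c$.
\end{itemize}
For (M2), approximate a good $\theta'\le\theta$ by the measures $\theta'^{(i)}$ and use Proposition \ref{p:good}(a).

\begin{lemma}\label{l:limit}
Let $\mu_n\to\mu'$. Then $(\theta,\sigma_{\mu'})$ misses $c$ under either of these hypotheses.

\textup{(a)} $(\theta,\sigma_{\mu_n})$ misses $c$ for all $n$.

\textup{(b)} $(\theta_{n,x},\nu^x_{\mu_n})$ misses $c_{n,x}$ for $\mu_n$-a.e.\ $x$, the norms $\|\theta_{n,x}\|_t$ are bounded, and $(\theta_{n,x},c_{n,x})\to(\theta,c)$ uniformly in $x$.
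\end{lemma}

\begin{proof}
We may assume that $\theta$ is $t$-Frostman. Put $\sigma_{n,g}=\int\nu^x_{n,g}\,d\mu_n(x)$, so that $[\sigma_{n,g}]\lesssim M$. In case (a), $h_{\theta,\sigma_{n,g}}(c)=0$. In case (b), uniform continuity gives $h_{\theta,\nu^x_{n,g}}(c)\to0$ uniformly in $x$, so $h_{\theta,\sigma_{n,g}}(c)\to0$. A weak limit $\sigma_g$ of $\sigma_{n,g}$ therefore satisfies
\[
\sigma_g\le\sigma_{\mu'},\qquad(\sigma_{\mu'}-\sigma_g)(S)\le\eps,\qquad h_{\theta,\sigma_g}(c)=0.
\]
If $\nu'\le\sigma_{\mu'}$ is good, then $\min(\nu',\sigma_g)\to\nu'$ as $\eps\to0$. Hence $h_{\theta,\nu'}(c)=0$.
\end{proof}

\begin{lemma}\label{l:flat}
Let $\mu\in\cF$, $\dim V=k$ and $|c|<1$.

\textup{(a)} $\sigma_\mu(N_c(V))>0$.

\textup{(b)} If $\mu$ gives mass to a translate of $V$, $\theta$ is diffuse, and $(\theta,\sigma_\mu)$ misses $c$, then $\theta(N_c(V))=0$.
\end{lemma}

\begin{proof}
(a) Otherwise $P_{V^\perp}$ is bi-Lipschitz on $\spt\mu$, which is impossible since $d-k<d/2$.

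(b) Let $\mu_V$ be the restriction of $\mu$ to the translate, and let $\nu$ be surface measure on $S(V)$. For $e\in S(V)$, Cauchy--Schwarz gives $\mu_V\times\mu_V\{\dist(z-x,\R e)\le\delta\}\gtrsim\delta^{k-1}$. Integrate over a compact set $\Theta\subset S(V)$ and let $\delta\to0$. Since $\mu$ has finite $(k-1)$-energy, dominated convergence yields
\[
\nu(\Theta)\lesssim\iint_{\overline{z-x}\in\pm\Theta}|z-x|^{1-k}\,d\mu_V(x)\,d\mu_V(z).
\]
So $\nu\ll\sigma_\mu$, and $\Lambda_c^\delta(\theta^{(i)},\nu)\to0$ for every $i$. For $\omega\in N_c(V)$, the image of $\nu$ under $\omega'\mapsto\omega\cdot\omega'$ has positive continuous density near $c$. Apply Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pinned} using Propositions \ref{p:diffuse}--\ref{p:right}]
By a theorem of Marstrand \cite{Mar} (see \cite[Section 1]{HKK}), a planar Borel set of dimension greater than $1$ has a point from which almost every half-line meets the set again. Every angle occurs at such a point. By the slicing theorem \cite[Theorem 10.11]{Mattila}, the conclusion therefore holds whenever $E$ meets some $n$-plane, $n\ge2$, in dimension greater than $n-1$. Slicing by a hyperplane also reduces $d=3,5,7$ to $d=2,4,6$. So we may use our standing assumptions on $d$.

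Passing to a subset, assume that $E$ is compact and that $\mu=\mathcal H^s|_E$ is nonzero and $s$-Frostman, with $d/2<t<t'<s<k$. If $\mu$ gives mass to a $k$-plane, we are done. Otherwise $\nu^x:=\nu^x_\mu$ is diffuse for a.e.\ $x$. Suppose that each $x\in E$ omits some angle in $(0,\pi)$.

\emph{Step 1: tangent measures.} Transport $r^{-s}\mu|_{B(x,r)}$ by $y\mapsto(y-x)/r$. By the upper density theorem, for a.e.\ $x$ these measures have a nonzero weak limit along some sequence $r\to0$. Select one, $\mu_x$, measurably, using the Jankov--von Neumann theorem.

Let $(\theta_x,c_x)$ be a measurable family on a set $A\subset E$, with $\theta_x$ diffuse. By Lusin's theorem, $A$ is exhausted up to a null set by compact sets $A_0$ on which $c_x$ and all $\theta_x^{(i)}$ are continuous. At a density point $x_0$ of $A_0$, replacing $\mu$ by $\mu|_{A_0}$ does not change the limit $\mu_{x_0}$. This gives a sequence $\mu_n\to\mu_{x_0}$ on whose supports $(\theta_x^{(i)},c_x)$ converges uniformly to $(\theta_{x_0}^{(i)},c_{x_0})$.

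First take $\theta_x=\nu^x$ and let $A$ be the set of points that omit $\pi/2$. Since $\nu^x$ is carried by directions from $x$ to $E$, Proposition \ref{p:right} shows that $\mu(A)=0$. Hence there are an interval $I$, a set $A$ of positive measure, and a measurable choice of $c_x$ interior to $I$, such that $\arccos c_x\notin\cA_x(E)$ for $x\in A$. The set of directions from $x$ to $E$ is $\sigma$-compact, so $(\nu^x,\nu^x)$ misses $c_x$.

By Lemma \ref{l:limit}(b) and (M1), every measurable diffuse family satisfies
\begin{equation}\label{freeze}
(\theta_x,\nu^x)\text{ misses }c_x\text{ a.e.\ on }A\quad\Rightarrow\quad(\theta_x,\sigma_{\mu_x})\text{ misses }c_x\text{ a.e.\ on }A.
\end{equation}

\emph{Step 2: making the legs independent.} Apply \eqref{freeze} with $\theta_x=\nu^x$. If $\mu_x$ gives mass to a $k$-plane, then $\nu^x(N_{c_x}(V_x))=0$ for some $V_x$, by Lemma \ref{l:flat}(b). Fix $c'\in(\max_I|\tau|,1)$. Each $N_{c_x}(V_x)$ contains $N_{c'}(V)$ for some $V$ in a fixed finite family. The set $\{x:\nu^x(N_{c'}(V))=0\}$ is $\mu$-null, by Lemma \ref{l:flat}(a) applied to the restriction of $\mu$ to it. So for a.e.\ $x\in A$, $\mu_x$ gives no mass to $k$-planes, and $\sigma_{\mu_x}$ is diffuse.

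By (M2), $(\sigma_{\mu_x},\nu^x)$ misses $c_x$. A second use of \eqref{freeze} gives a point $x$ such that $\sigma_0:=\sigma_{\mu_x}$ is diffuse and $(\sigma_0,\sigma_0)$ misses $c:=c_x$.

Apply Proposition \ref{p:reg} to $\mu_x$ and put $\sigma=\sigma_{\mu^*}$. By (M1) and Lemma \ref{l:limit}(a), $(\sigma_0,\sigma)$ misses $c$. By the two parts of Lemma \ref{l:flat}, $\mu^*$ gives no mass to $k$-planes, so $\sigma$ is diffuse. By (M2), $(\sigma,\sigma_0)$ misses $c$. Using (M1) and Lemma \ref{l:limit}(a) again, we find that $(\sigma,\sigma)$ misses $c$.

\emph{Step 3: the contradiction.} For $\chi$ as in Proposition \ref{p:reg}(b), we have
\[
\int f_\chi(e,c)\,d\sigma^{(i)}(e)=h_{\chi\sigma,\sigma^{(i)}}(c)=0
\]
for all $i$. By continuity, $f_\chi(\cdot,c)$ vanishes on all of $\spt\sigma$. A partition of unity now gives
\begin{equation}\label{vanish}
\Lambda_c^\delta(\sigma|_K,\nu)\to0\quad\text{for every compact }K\subset S\setminus Z\text{ and every finite }\nu\text{ on }\spt\sigma.
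\end{equation}
If $Z$ is countable, this contradicts Proposition \ref{p:pos}. Otherwise $Z$ contains a great circle $S(W)$, and we take $\nu$ to be arclength on it. Fatou's lemma and \eqref{vanish} give $\sigma(N_c(W)\setminus Z)=0$. Also $\sigma(Z)=0$, because $\sigma$ is diffuse. But $N_c(W)$ is an open set containing $S(W)\subset\spt\sigma$. This is a contradiction.
\end{proof}

\section{Radial projections and heavy plates}\label{sec:radial}

In this section $m<s<k$, and $\mu_1,\mu_2$ are $s$-Frostman probability measures on the unit ball with disjoint supports $E_1,E_2$. Implicit constants depend on the measures only through $\|\mu_i\|_s$ and $\dist(E_1,E_2)$. We quote three results in the forms given in \cite[Theorem 3.1, Lemma 3.3 and Theorem 6.3]{DORZ}.

\begin{theorem}[Ren \cite{Ren}]\label{ren}
Given $\eta,\eps>0$, there is $\gamma=\gamma(\eta,\eps,s,k)>0$ with the following property. Let $\delta<r<1$, and let $A\subset E_1\times E_2$ be the set of pairs lying in a common $(r,k)$-plate of $(\mu_1+\mu_2)$-mass at least $\delta^\eta$. There is a set $B$ with $\mu_1\times\mu_2(B)\lesssim\delta^\gamma$ such that
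\[
\mu_2\big(T\setminus(A\cup B)|_x\big)\lesssim\delta^{s-\eps}r^{m-s}
\]
for every $x\in E_1$ and every $\delta$-tube $T$ through $x$.
\end{theorem}

\begin{lemma}[Ren \cite{Ren}]\label{few}
There is $N_0=N_0(s,k,d)$ such that, for $0<r,a\le1$, there is a family of $O(a^{-N_0})$ many $(2r,k)$-plates with the following property. Every $(r,k)$-plate of $(\mu_1+\mu_2)$-mass at least $a$ lies in one of them.
\end{lemma}

\begin{theorem}[Shmerkin \cite{Shm}]\label{shm}
Suppose that $\mu_2$ gives no mass to $k$-planes, and let $a>0$. There are $\gamma,r_0>0$ and a compact set $G\subset E_1\times E_2$ with $\mu_1\times\mu_2(G)\ge1-a$, such that $\mu_2(H\cap G|_x)\le r^\gamma$ for all $r\le r_0$ and all $(r,k)$-plates $H$ through $x$.
\end{theorem}

The last theorem requires power decay on $(r,k-1)$-plates, which holds here because $s>k-1$.

\begin{proof}[Proof of Proposition \ref{p:diffuse}]
It suffices to treat the radial projections of $\mu_2$ from $\mu_1$-a.e.\ point, where $\mu_1,\mu_2$ are normalized restrictions of $\mu$ to disjoint closed balls. Fix $\eps>0$ with $s-2\eps>t'$, and take $G$ from Theorem \ref{shm}. Apply Theorem \ref{ren} with dyadic $\delta$ and $r=\delta^\eps$, obtaining $A_\delta$ and $B_\delta$. Lemma \ref{few} gives
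\[
\mu_1\times\mu_2(A_\delta\cap G)\lesssim\delta^{\eps\gamma-N_0\eta},
\]
which is summable if $\eta$ is small. So almost every pair in $G$ belongs to only finitely many of the sets $A_\delta\cup B_\delta$. For a.e.\ $x$, the restriction of $\mu_2$ to $G|_x$ is therefore an increasing limit of measures with $(s-2\eps)$-Frostman radial projections from $x$. Let $a\to0$.
\end{proof}

For the thinnest plates we need the following known consequence of Orponen's radial projection theorem \cite{OrpRad}; see \cite[Section 3.2]{DIOWZ}. We include a proof to make the uniformity clear.

\begin{lemma}\label{orp}
For $\eps>0$ and $0<\delta<1$ there is a set $B$ with $\mu_1\times\mu_2(B)\lesssim\delta^{\eps(s-m)/m}$ such that $\mu_2(T\setminus B|_x)\lesssim\delta^{m-\eps}$ for every $x\in E_1$ and every $\delta$-tube $T$ through $x$.
\end{lemma}

\begin{proof}
Put $\mu=\mu_1+\mu_2$. Let $B$ consist of the pairs $(x,z)$ such that the $C\delta$-neighborhood of the line through them has $\mu$-mass greater than $\delta^{m-\eps}$. The tube bound is then immediate.

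For an $m$-dimensional subspace $U$, put $f_U(v)=\delta^{-m}\mu\{y:|P_Uy-v|\le C'\delta\}$. Given $(x,z)\in B$, we have $|P_U(x-z)|\le\delta$ for a set of $U$ of measure $\gtrsim\delta^m$. For these $U$, $f_U>\delta^{-\eps}$ on $B(P_Ux,\delta)$. Hence
\[
\mu_1\times\mu_2(B)\lesssim\iint_{\{f_U>\delta^{-\eps}\}}f_U^2\,dv\,dU.
\]
Let $R$ be a small multiple of $\delta^{-\eps/m}$. The part of $f_U$ with frequencies below $R$ is at most $\delta^{-\eps}/2$. By Plancherel and \eqref{energy}, the integral is therefore $\lesssim\int_{|\xi|\gtrsim R}|\widehat\mu|^2|\xi|^{m-d}\,d\xi\lesssim R^{m-s}$.
\end{proof}

\section{Construction of good measures and Proposition \ref{p:good}}\label{sec:good}

\begin{lemma}\label{plate}
Let $\delta=2^{-j}\le\beta\le1$, $M\ge1$ and $\dim V=k$. Suppose that $\nu$ has mass at most $1$, is carried by $\{\omega\in S:|P_{V^\perp}\omega|\le\beta\}$, and gives mass at most $M\delta^{d/2}\beta^{m-d/2}$ to each $\delta$-cap. Then, for $\tau\in I$,
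\[
\int|F_j^{\theta,\tau}|\,d\nu\lesssim_\eps M^{1/2}\delta^{2\gamma_0-\eps}\|\theta\|_t.
\]
\end{lemma}

\begin{proof}
Assume $j\ge1$ and $\|\theta\|_t\le1$. Put $\lambda=1/\delta$, $\psi_\lambda=\lambda\psi(\lambda\cdot)$ and $F=F_j^{\theta,\tau}$. Let $\Phi(\omega)=\phi(P_{V^\perp}\omega/\beta)$, with $\phi\ge0$ a bump function equal to $1$ on a large ball. We prove
\begin{equation}\label{L2}
\int_S\Phi|F|^2\,d\omega\lesssim\lambda^{1-t+O(\eps)}\beta^{d/2-m}.
\end{equation}
The proof allows $\theta$ to be signed and $\psi$ to be replaced by its derivatives, so \eqref{L2} also holds for $\delta^{|\kappa|}\partial^\kappa F$. Cauchy--Schwarz and Sobolev's inequality on $\delta$-caps then give the lemma.

We may assume that $\theta$ is supported in a small cap. The left side of \eqref{L2} equals $\iint K\,d\theta\,d\theta$, where
\[
K(\omega',\omega'')=\int\psi_\lambda(\omega\cdot\omega'-\tau)\,\psi_\lambda(\omega\cdot\omega''-\tau)\,\Phi(\omega)\,d\omega.
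\]
Put $\Delta=\omega''-\omega'$ and $a=(\omega\cdot\omega',\omega\cdot\bar\Delta)$. Near $a=(\tau,0)$, the image of $\Phi\,d\omega$ has a smooth density whose derivatives of order $n$ are $O(\beta^{-n})$. The function $\psi_\lambda(a_1-\tau)\psi_\lambda(a_1-\tau+|\Delta|a_2)$ has frequency $\sim\lambda|\Delta|$ in $a_2$. Using Plancherel near $(\tau,0)$, and the decay of $\psi$ elsewhere, we get
\begin{equation}\label{K1}
|K|\lesssim\lambda\beta^{-1}(1+\beta\lambda|\Delta|)^{-N}.
\end{equation}
With $\beta=1$ this gives $\int|F|^2\lesssim\lambda^{1-t}$. That proves \eqref{L2} if $d$ is even or $\beta\gtrsim1$.

Now let $d=2m+1$, so that $m\ge4$, and let $\beta$ be small. By \eqref{K1} we need only consider $|\Delta|\le\ell:=\lambda^{\eps-1}/\beta$. We claim that there
\begin{equation}\label{K2}
|K|\lesssim\lambda^{1+O(\eps)}\beta^m(1+\lambda|P_V\Delta|)^{-3/2}.
\end{equation}
Write $\omega=\sqrt{1-|y|^2}\,\zeta+y$, with $\zeta\in S(V)$, $y\in V^\perp$ and $|y|\lesssim\beta$. The $y$-integral contributes $\beta^m$. For fixed $y$ the inner integral is
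\[
\int_{S(V)}\psi_\lambda(\zeta\cdot p-\tau_1)\,\psi_\lambda(\zeta\cdot p+\zeta\cdot q-\tau_2)\,d\zeta,
\]
where $p,q\in V$, $|q|\sim|P_V\Delta|$, $|\tau_1|\ge|\tau|/2$ and $|\tau_1-\tau_2|\lesssim\lambda^{\eps-1}$. It is negligible unless $|p|\gtrsim1$, and then it is $O(\lambda)$. This suffices if $\lambda|q|\le\lambda^{2\eps}$.

If $\lambda|q|>\lambda^{2\eps}$, the integrand is negligible unless $|\zeta\cdot p|\gtrsim1$ and $|\zeta\cdot\bar q|\lesssim\lambda^{-\eps}$. So we may assume $|p\wedge\bar q|\gtrsim1$. The density of $(\zeta\cdot p,\zeta\cdot\bar q)$ is then a nondegenerate linear image of $C(1-|a|^2)_+^{(m-3)/2}$, which is $\frac12$-H\"older because $m\ge4$. Integrating first in the second variable and using $\int\psi=0$, we obtain $O(|q|^{-1}(\lambda|q|)^{-1/2})$. This proves \eqref{K2}.

Fix $\omega'$, put $\varrho=|P_{V^\perp}\omega'|$, and let $\delta\le r\lesssim\ell$. If $|P_V\Delta|\le r$, then $\big||P_{V^\perp}\omega''|-\varrho\big|\le2r/\varrho$. So the set of $\omega''$ with $|P_V\Delta|\le r$ and $|\Delta|\le\ell$ is covered by
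\[
\lesssim(\ell/r)^{m-1}\min(\ell/r,1/\varrho)\le(\ell/r)^{m-1/2}\varrho^{-1/2}
\]
balls of radius $r$. Moreover $\int\varrho^{-1/2}\,d|\theta|\lesssim1$, since $|\theta|\{\varrho\le u\}\lesssim u^{t-m}$ and $t-m>1/2$. Summing over dyadic $r$ and using $t<m+1$,
\[
\iint|K|\,d|\theta|\,d|\theta|\lesssim\lambda^{1+O(\eps)}\beta^m\sum_{r\ge\delta}(\lambda r)^{-3/2}r^t(\ell/r)^{m-1/2}\lesssim\lambda^{1-t+O(\eps)}\beta^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:good}]
Part (a) is Lemma \ref{plate} with $\beta=1$ and with $\beta=\delta$.

For (b), partition space into small cubes. Discard pairs of nearby cubes, and then cubes of very small mass. This loses at most $\eps/2$, uniformly in $n$. What remains is a bounded number of pairs of measures $\mu_1,\mu_2$ which, after normalization, are as in Section \ref{sec:radial} with uniform constants. On these the weight $|z-x|^{-d/2}$ is bounded.

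Fix small $\eta,\eps_1>0$ and a large integer $J$. For dyadic $\delta=2^{-j}$ put $\beta_i=\delta^{i/J}$. For $0<i<J$, let $A_i,B_i$ be given by Theorem \ref{ren} with $r=\beta_i$ and exponents $\eta,\eps_1$. Let $A_0=E_1\times E_2$ and $A_J=\emptyset$, and let $B_J$ be given by Lemma \ref{orp}. The set $B^\delta=\bigcup_iB_i$ has measure $\lesssim\delta^\gamma$ for some $\gamma>0$.

Sort the pairs outside $B^\delta$ by the largest $i$ for which they lie in $A_i$. Fix $x$. A pair in class $i$ avoids $A_{i+1}\cup B_{i+1}$. So the radial projection from $x$ of this class gives each $\delta$-cap mass
\[
\lesssim\delta^{s-\eps_1}\beta_{i+1}^{m-s}\le\delta^{-\eps_1-1/J}\,\delta^{d/2}\beta_i^{m-d/2}.
\]
By Lemma \ref{few}, this projection is a sum of $O(\delta^{-N_0\eta})$ measures, each within $O(\beta_i)$ of some $S(V)$. Apply Lemma \ref{plate} to each. If $\eta$, $\eps_1$ and $1/J$ are small, the integral of $|F_j^{\theta,\tau}|$ over all classes is $O(\delta^{\gamma_0}\|\theta\|_t)$.

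Define $\nu^x_{n,g}$ by also deleting the pairs in $B^\delta$ for all dyadic $\delta\le\delta_0$. This loses at most $\eps/2$ if $\delta_0$ is small. The finitely many scales $\delta>\delta_0$ are estimated trivially.
\end{proof}

\section{Regular measures and Proposition \ref{p:reg}}\label{sec:reg}

\subsection{An ergodic blow-up}
We code $[0,1)^d$ by binary expansions and work with measures on the compact coding space, which we also regard as measures on $[0,1]^d$. Let $Q_n(x)$ be the cube (cylinder) of level $n$ containing $x$. The \emph{component} $\nu^{x,n}$ is the restriction of $\nu$ to $Q_n(x)$, normalized and magnified to unit size.

A \emph{CP-distribution} is a law for a pair $(\nu,x)$ under which $x$ has conditional law $\nu$, and which is invariant under magnification of $Q_1(x)$. We use two standard facts \cite{Fur}, \cite[Section 7]{HS}. First, if $x$ has law $\mu$ and $n$ is uniform in $[0,N)$, then every weak limit of the laws of $\mu^{x,n}$ as $N\to\infty$ defines a CP-distribution. Second, ergodic components of CP-distributions are CP-distributions.

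Normalize $\mu$ to be an $s$-Frostman probability measure on $[0,1)^d$, and fix $s'\in(t',s)$. Put $L_n(x)=-\log\mu(Q_n(x))$ and
\[
G_n=\{x:L_{n+j}(x)-L_n(x)\ge s'j\text{ for all }j\ge0\}.
\]
The nondecreasing sequence $\min_{j\ge n}(L_j-s'j)$ is at most $0$ for $n=0$, and is always at least $(s-s')n-C$. It increases from $n$ to $n+1$ only if $x\in G_n$, and then by at most $L_{n+1}-L_n$. Since $\int(L_{n+1}-L_n)^2\,d\mu\lesssim1$, Cauchy--Schwarz gives $N^{-1}\sum_{n<N}\mu(G_n)\gtrsim1$ for large $N$.

Let $\tilde\mu^{x,n}\le\mu^{x,n}$ be the part that comes from $G_n$. It gives mass at most $2^{-s'j}$ to every cube of level $j$. Call $\nu$ \emph{admissible} if some nonzero $\mu'\le\nu$ is a limit of measures $\tilde\mu^{x,n}$. Take a weak limit of the joint laws of $(\mu^{x,n},\tilde\mu^{x,n})$. Its first marginal is a CP-distribution under which $\nu$ is admissible with positive probability. Fix an ergodic component $\PP$ with the same property.

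Let $H_n$ denote Shannon entropy for the dyadic partition of level $n$. For a subspace $U$, concavity of entropy and invariance give
\[
\E H_{n+l}(P_U\nu)\ge\E H_n(P_U\nu)+\E H_l(P_U\nu)-C.
\]
Hence
\begin{equation}\label{rho}
\rho(U):=\lim_n\frac{\E H_n(P_U\nu)}n=\sup_n\frac{\E H_n(P_U\nu)-C}n.
\end{equation}
Moving $U$ by $2^{-n}$ changes $H_n$ by $O(1)$, so $\rho$ is lower semicontinuous. For each $U$, almost surely $P_U\nu$ has lower local dimension at least $\rho(U)$ almost everywhere \cite[Section 8]{HS}. By Fatou's lemma equality holds:
\begin{equation}\label{locdim}
\text{almost surely, }P_U\nu\text{ has lower local dimension }\rho(U)\text{ almost everywhere.}
\end{equation}
By the ergodic theorem, $-n^{-1}\log\nu(Q_n(x))\to D:=\rho(\R^d)$ almost surely. Admissibility gives $D\ge s'$. Define the compact set of \emph{heavy directions}
\[
Z=\{\omega\in S:\rho(\omega^\perp)\le t'\}.
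\]

\subsection{The heavy directions}
We use Hochman's inverse theorem.

\begin{theorem}[{\cite[Theorem 2.8]{Hoc}}]\label{inverse}
Given $\eps,R>0$ and $l_0\in\mathbb N$, there is $\kappa>0$ such that the following holds for large $l$. Let $\sa,\sbb$ be probability measures on $[-R,R]^{d-1}$ with $H_l(\sa*\sbb)<H_l(\sa)+\kappa l$. Then there are subspaces $V_0,\dots,V_l$ with this property. Choose $i$ uniformly in $\{0,\dots,l\}$, and independent random components $\sa',\sbb'$ of level $i$. With probability greater than $1-\eps$,
\[
H_{l_0}(\sa')\ge H_{l_0}(P_{V_i^\perp}\sa')+(\dim V_i-\eps)l_0-O(1),
\]
and $\sbb'$ gives mass at least $1-\eps$ to the $\eps$-neighborhood of a translate of $V_i$.
\end{theorem}

\begin{lemma}\label{heavy}
We have $\dim_HZ\le t'$. If $Z$ is uncountable, it contains a great circle.
\end{lemma}

\begin{proof}
Suppose that $Z$ carries a Frostman measure with exponent $t''\in(t',s')$. Kaufman's energy argument shows that, for a.e.\ $\nu$, the measure $P_{\omega^\perp}\nu$ has lower dimension at least $t''$ for almost every $\omega$ with respect to it. By Fubini and \eqref{locdim}, this contradicts the definition of $Z$.

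Let $Z$ be uncountable. The graph of $\omega\mapsto\rho(\omega^\perp)$ over $Z$ has a non-isolated point. So there are $\omega_j\to\omega$ in $Z$, with $\omega_j\ne\omega$, such that $\rho(\omega_j^\perp)\to a:=\rho(\omega^\perp)$. Write $\omega_j$ as a multiple of $\omega-r_j\zeta_j$, with $r_j>0$ and $\zeta_j\in S(\omega^\perp)$. We may assume $\zeta_j\to\zeta$. Put $W=\operatorname{span}(\omega,\zeta)$. We claim that
\begin{equation}\label{sat}
\rho(W^\perp)+1\le a.
\end{equation}
Then every $\omega'\in S(W)$ has $\rho(\omega'^\perp)\le\rho(W^\perp)+1\le t'$, which proves the lemma.

Put $n=\lfloor\log(1/r_j)\rfloor$ and $Q=Q_n(x)$, and let $x_Q$ be the center of $Q$. Define random vectors in $\omega^\perp$ by
\[
X=P_{\omega^\perp}x,\qquad Y=r_j(\omega\cdot x_Q)\zeta_j.
\]
Up to an error $O(2^{-2n})$, the sum $X+Y$ is the projection of $x$ to $\omega^\perp$ along $\omega_j$. A subscript $i$ will denote the dyadic cell of level $i$, and all entropies of random variables are conditional on $\nu$. By \eqref{rho} and invariance, as $j\to\infty$,
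\begin{gather*}
H(X_{2n}|X_n)=na+o(n),\qquad H(X_{2n}|X_n,Q)=na+o(n),\\
H\big((X+Y)_{2n}|(X+Y)_n\big)\le na+o(n),\\
H(Y_{2n}|X_{2n})=H(Q)+H(X_{2n}|Q)-H(X_{2n})+O(1)=n(D-a)+o(n).
\end{gather*}

Fix $l$ and choose $i$ uniformly in $[n,2n-l]$. Let $\sa,\sbb$ be the conditional laws of $X,Y$ given $(\nu,X_i,Y_i)$, magnified to unit size. Since $Y$ is a function of $Q$, the mutual information of $X_{i+l}$ and $Y_{i+l}$ given $(X_i,Y_i)$ is at most
\[
H(X_{i+l}|X_i)-H(X_{i+l}|X_i,Q).
\]
Its average over $i$ is $o(1)$. By Pinsker's inequality, the conditional joint law at level $i+l$ is therefore $o(1)$-close in mean to the product law. Averaging the entropy relations over $i$ gives
\[
\E H_l(\sa*\sbb)\le la+O(1),\qquad\E H_l(\sa)\ge la-o(1),\qquad\E H_l(\sbb)\ge l(D-a)-o(1).
\]
We always have $H_l(\sa*\sbb)\ge H_l(\sa)-O(1)$. So the hypothesis of Theorem \ref{inverse} holds with probability $1-O(1/(\kappa l))$.

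Apply that theorem with $\eps=4^{-l_0}$, letting first $j$, then $l$, and then $l_0$ tend to infinity. Averaging entropy over levels gives $\E H_{l_0}(\sbb')\ge l_0(D-a)-o(1)$. Since $\sbb'$ lies on a line parallel to $\zeta_j$, we have $H_{l_0}(\sbb')\ge l_0(D-a)/3$ with probability at least $(D-a)/2$. In that event, the part of $\sbb'$ near a translate of the subspace in Theorem \ref{inverse} has diameter at least $2^{-l_0}$. So this subspace contains a unit vector within $O(2^{-l_0})$ of $\zeta$. Consequently, with probability at least $(D-a)/3>0$,
\begin{equation}\label{sat2}
H_{l_0}(\sa')\ge H_{l_0}(P_{\zeta^\perp}\sa')+l_0-O(1).
\end{equation}

The measure $\sa'$ is the magnified conditional law of $X$ given $(\nu,X_{i'},Y_i)$, for a random $i'\ge i$. Hence $\E H_{l_0}(\sa')\le l_0a+o(1)$. Conditioning further on $Q_{i'}(x)$ writes $\sa'$ as an average of translated projections of pieces of components $\nu^{x,i'}$. Each component is cut by $X_{i'}$ into $O(1)$ pieces, and the components have the same law as $\nu$. By \eqref{locdim} and concavity of entropy, with probability tending to $1$,
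\[
H_{l_0}(\sa')\ge l_0(a-o(1)),\qquad H_{l_0}(P_{\zeta^\perp}\sa')\ge l_0(\rho(W^\perp)-o(1)).
\]
The first of these bounds and the bound on the mean imply that $H_{l_0}(\sa')/l_0\to a$ in probability. Now \eqref{sat2} gives \eqref{sat}.
\end{proof}

\subsection{Ball inflation}

\begin{lemma}\label{inflate}
There are an admissible $\nu$, a corresponding $\mu'$, and a nonzero $\mu^*\le\mu'$ with $Z\subset\spt\sigma_{\mu^*}$, such that each $\omega_0\notin Z$ has the following property for some $\eta>0$. Let $r\lesssim1$ and $\delta<1/2$. Let $K$ be a continuous positive definite function with $|K|\le1$, supported in $B(0,r)$, such that
\[
|K(u)|\le\delta^d\quad\text{whenever}\quad|P_{\omega_0^\perp}u|\ge\eta|u|+\delta r.
\]
Then $\iint K(x-z)\,d\mu^*(x)\,d\mu^*(z)\lesssim_{\omega_0}(r\delta)^t$.
\end{lemma}

\begin{proof}
Fix $\omega_0\notin Z$ and a large integer $l$, and put $\eta=2^{-l}$. Let $Q$ be a cube of level $n$. For subcubes $q,q'$ of level $n+l$, write $q\sim q'$ if their centers project to $\omega_0^\perp$ within $3\sqrt d\,2^{-n-l}$ of each other. Put
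\[
p(q)=\nu(Q)^{-1}\sum_{q'\sim q}\nu(q')\le1.
\]
For $n=0$, Jensen's inequality gives $\E[-\log p(Q_l(x))]\ge\E H_l(P_{\omega_0^\perp}\nu)-C$. This exceeds $lt'$ if $l$ is large. By the ergodic theorem, almost every $(\nu,x)$ has a residue class modulo $l$ along which the averages of $-\log p(Q_{n+l}(x))$ converge to a limit greater than $lt'$. Recall also that $D>t'$. So for $n_0\le n_1$ in this class,
\begin{equation}\label{prod}
\nu(Q_{n_0}(x))\le C(x)2^{-t'n_0},\qquad\nu(Q_{n_0}(x))\prod_{\substack{n_0<n\le n_1\\ n\equiv n_0\ (l)}}p(Q_n(x))\le C(x)2^{-tn_1}.
\end{equation}

The asserted property at $\omega_0$ implies the same property near $\omega_0$, with $\eta/2$ in place of $\eta$. So it suffices to treat countably many $\omega_0$. Choose an admissible $\nu$ that satisfies \eqref{prod} for all of these and $\nu$-a.e.\ $x$, and that satisfies \eqref{locdim} for $U=\omega^\perp$ with $\omega$ in a countable dense subset of $Z$. Choose a set $G$ with $\mu'(G)>0$ on which each of the countably many functions $C(x)$ is bounded. Put $\mu^*=\mu'|_G$.

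If $\omega\notin\spt\sigma_{\mu^*}$, then $P_{\omega^\perp}$ is bi-Lipschitz on $\spt\mu^*$. So $P_{\omega^\perp}\mu^*\le P_{\omega^\perp}\nu$ is $s'$-Frostman. By \eqref{locdim}, this is impossible for $\omega$ in our dense subset of $Z$. Hence $Z\subset\spt\sigma_{\mu^*}$.

Let $\|\cdot\|_K$ be the Hilbert seminorm on measures defined by $K$. Splitting $G$ into $l$ parts, we may assume that the residue class is constant. Choose $n_0\le n_1$ in it with $2^{-n_0}\sim r$ and $\delta r\le2^{-n_1}\lesssim\delta r$; if this is impossible, then $\delta r\gtrsim1$ and there is nothing to prove. Write $\mu^*_Q=\mu^*|_Q$. The support of $K$ gives $\|\mu^*\|_K^2\lesssim\sum_Q\|\mu^*_Q\|_K^2$, summed over cubes of level $n_0$.

For a cube $Q$ of level $n\le n_1-l$, we have $|K(x-z)|\le\delta^d$ on $q\times q'$ unless $q\sim q'$. For $q\sim q'$ use
\[
2|\langle\mu^*_q,\mu^*_{q'}\rangle_K|\le\frac{\nu(q')}{\nu(q)}\|\mu^*_q\|_K^2+\frac{\nu(q)}{\nu(q')}\|\mu^*_{q'}\|_K^2.
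\]
Since $\mu^*\le\nu$, we obtain
\[
\frac{\|\mu^*_Q\|_K^2}{\nu(Q)}\le\sum_{q\subset Q}p(q)\frac{\|\mu^*_q\|_K^2}{\nu(q)}+\delta^d\mu^*(Q).
\]
Iterate from level $n_0$ to level $n_1$, where $\|\mu^*_q\|_K^2\le\nu(q)\mu^*(q)$. By \eqref{prod}, for $Q$ of level $n_0$,
\[
\|\mu^*_Q\|_K^2\lesssim\mu^*(Q)\big(2^{-tn_1}+r^{t'}\delta^d\log(1/\delta)\big)\lesssim\mu^*(Q)(r\delta)^t.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:reg}]
Only (b) remains. Let $\omega_0\notin Z$, let $\Omega$ be the cap of radius $\eta/10$ about it, and put $\sigma=\sigma_{\mu^*}$. Below, $r\lesssim1$ runs over dyadic numbers.

Apply Lemma \ref{inflate} to a nonnegative positive definite bump function adapted to a tube of length $r$ and width $r\delta$, with direction $\omega\in\Omega$. This gives
\[
\sigma(B(\omega,\delta))\lesssim\sum_rr^{-d/2}(r\delta)^t\lesssim\delta^t,
\]
so $\chi\sigma$ is $t$-Frostman.

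Write $|u|^{-d/2}=\sum_rr^{-d/2}\varphi(u/r)$ for $0<|u|\le\sqrt d$, with $\varphi$ smooth, radial and supported in $|u|\sim1$. For smooth $g$ on $S$, extended to be homogeneous of degree $0$,
\[
\int g\,d\sigma=\int\widehat{\varphi g}\,w\,d\xi,\qquad w(\xi)=\sum_rr^{-d/2}|\widehat{\mu^*}(\xi/r)|^2.
\]
By \eqref{energy}, $\int_{|\xi|\le R}w\lesssim R^{d-s'}$. By the coarea formula, the required density is
\begin{equation}\label{dens}
f_\chi(e,\tau)=\int\widehat{\varsigma_{e,\tau}}\,w\,d\xi,
\end{equation}
provided this integral converges absolutely and uniformly. Here $\varsigma_{e,\tau}$ is a smooth measure on the cone $\{e\cdot u=\tau|u|\}$, supported where $|u|\sim1$ and $\bar u\in\Omega$.

Let $\Gamma$ be the union of the lines through $0$ that are normal to this cone at points with $\bar u\in2\Omega$. Stationary phase in the $d-2$ angular variables, followed by integration by parts in $|u|$, gives the standard bound
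\[
|\widehat{\varsigma_{e,\tau}}(\xi)|\lesssim|\xi|^{-(d-2)/2}(1+\dist(\xi,\Gamma))^{-N},\qquad|\xi|\ge1.
\]
Since $\tau\ne0$, the set $\Gamma\setminus\{0\}$ lies in the smooth hypersurface $\{|e\cdot\xi|=\sqrt{1-\tau^2}\,|\xi|\}$. Its normals along $\Gamma$ lie in $\pm2\Omega$.

Choose a smooth positive measure $\Gamma_\lambda$ on this hypersurface, adapted to the scale $\lambda$, which dominates surface measure on $\Gamma\cap\{|\xi|\sim\lambda\}$ and on whose support the normals lie in $\pm3\Omega$. Its mass is $O(\lambda^{d-1})$. Choose an integrable $\Phi\gtrsim(1+|\xi|)^{-N}$ with $\widehat\Phi$ supported in the unit ball. For $|\xi|\sim\lambda$,
\[
(1+\dist(\xi,\Gamma))^{-N}\lesssim\Gamma_\lambda*\Phi(\xi)+\lambda^{-N}.
\]
The kernel $K_r(u)=\lambda^{1-d}\widehat{\Gamma_\lambda}(u/r)\widehat\Phi(u/r)$ is positive definite. By nonstationary phase, a constant multiple of it satisfies the hypotheses of Lemma \ref{inflate} with $\delta=\lambda^{\eps-1}$. Hence
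\[
\int(\Gamma_\lambda*\Phi)\,w\,d\xi=\lambda^{d-1}\sum_rr^{-d/2}\iint K_r(x-z)\,d\mu^*\,d\mu^*\lesssim\lambda^{d-1-t(1-\eps)}.
\]
So the region $|\xi|\sim\lambda$ contributes $O(\lambda^{d/2-t(1-\eps)})$ to \eqref{dens}, uniformly in $(e,\tau)$. This is summable for small $\eps$, and $f_\chi$ is continuous.
\end{proof}

\section{Positivity and Proposition \ref{p:pos}}\label{sec:pos}

On a space of even dimension, let $g$ be the rotation by $\arccos c$ in each of a full set of orthogonal coordinate planes. Then $u\cdot gu=c|u|^2$. If $d$ is even, put $\kappa_u=\delta_{gu}$. If $d$ is odd, write $u=(u_1,u_2)\in\R^3\times\R^{d-3}$, and let $\kappa_u$ be the uniform probability measure on
\[
\{(v_1,gu_2):\ |v_1|=|u_1|,\ u_1\cdot v_1=c|u_1|^2\}.
\]
In both cases $\kappa_u$ is carried by the sphere $\Sigma_u=\{v:|v|=|u|,\ u\cdot v=c|u|^2\}$.

The operator $BF(u)=\int F\,d\kappa_u$ preserves positivity and commutes with the Fourier transform. Indeed, $g$ is orthogonal, and the average on $\R^3$ is a scalar on each space of radial functions times spherical harmonics of a fixed degree. These spaces are preserved by the Fourier transform. For $h\in O(d)$ let $B_h$ be the conjugate of $B$ by $h$. By invariance, $\int B_hF(u)\,dh$ is the mean of $F$ over $\Sigma_u$.

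The group $O(d)$ acts transitively on $\{(\omega,\omega')\in S\times S:\omega\cdot\omega'=c\}$, which has dimension $2d-3$. The compact subset $\mathcal V=\{(u,v):|u|=1,\ v\in\spt\kappa_u\}$ has dimension at most $d<2d-3$. Since $Z$ is countable, $h\mathcal V$ is disjoint from $Z\times Z$ for a.e.\ $h$. By compactness there are a nonempty open set $O\subset O(d)$, a compact set $K\subset S\setminus Z$ and $\eps>0$ with the following property. Every pair of directions within $\eps$ of $h\mathcal V$, for some $h\in O$, has an entry in $K$.

Let $F_0$ be the image of $\mu\times\mu$ under $(x,z)\mapsto z-x$. Let $\phi_\delta\ge0$ be a compactly supported approximate identity with $\widehat\phi\ge0$. Put $F=F_0*\phi_\delta$ and $F_a=a^dF(a\,\cdot)$ for $1\le a\le2$. Their Fourier transforms are nonnegative, and are bounded below near the origin. Therefore
\[
\langle B_hF_a,F\rangle=\langle B_h\widehat{F_a},\widehat F\rangle\gtrsim1,
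\]
uniformly in $h$, $a$ and $\delta\le1$. Integrating over $h\in O$ and $a\in[1,2]$, we get
\[
1\lesssim\iint L_\delta(u,v)\,dF_0(u)\,dF_0(v),
\]
where $0\le L_\delta\lesssim\delta^{-d}$, and $L_\delta$ vanishes unless $|u|+\delta\sim|v|+\delta$. The region $|u|\le C\delta$ contributes $O(\delta^{2s-d})$.

Suppose $|u|\sim2^i\delta>C\delta$, with $C$ large. Then $L_\delta$ vanishes unless $|\bar u\cdot\bar v-c|\lesssim2^{-i}$ and one of $\bar u,\bar v$ lies in $K$. To bound its size, enlarge $O$ to $O(d)$. Averaging over $h$ and $a$ then spreads $\kappa_u$ over a piece of a cone of area $\sim|u|^{d-1}$, so
\[
L_\delta(u,v)\lesssim\delta^{-1}|u|^{1-d}\sim2^i|u|^{-d/2}|v|^{-d/2}.
\]
Sum over $\delta=2^{-1},\dots,2^{-n}$. For fixed $i$, each pair $(u,v)$ is counted $O(1)$ times. Since $\sigma_\mu$ is the image of $|u|^{-d/2}dF_0(u)$ under $u\mapsto\bar u$, we obtain
\[
n\lesssim1+\sum_{1\le i\le n+C}\Lambda_c^{C2^{-i}}(\sigma_\mu|_K,\sigma_\mu).
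\]
So the terms of the sum cannot tend to zero. This proves Proposition \ref{p:pos}.\qed

\section{The right angle and Proposition \ref{p:right}}\label{sec:right}

We combine the estimate behind the projection and slicing theorems of Falconer \cite{Fal} and Orponen \cite{OrpSlice} with a removal of heavy slabs. Write $d\PP_n=d\theta_{n,x}(e)\,d\mu_n(x)$, and put
\[
D_j^\nu(e,v)=\int\psi_j(v-e\cdot z)\,d\nu(z),\qquad D_j^*(e,v)=\sup_{v'}\frac{|D_j^{\mu_n}(e,v')|}{1+2^j|v-v'|}.
\]
Partition $S\times\R$ into cells $\square$, each the product of a cap and an interval of size $2^{-j}$. Plancherel's theorem, \eqref{energy} and Sobolev's inequality give
\begin{equation}\label{cells}
\sum_\square\sup_\square|D_j^\nu|^2\lesssim2^{j(d+1-s)}\nu(\R^d)
\end{equation}
when $\nu\le\mu_n$ or $\nu\le\mu'$. The bound $O(2^{j(d+1-s)})$ follows for $D_j^*$.

Fix $0<2\eps<s+t-d$ and $L\ge1$. Let $G_j$ be the set of $(x,e)$ with $D_i^*(e,e\cdot x)\le L2^{-\eps i}$ for all $i<j$. For such a pair,
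\[
\mu_n\{z:|e\cdot(z-x)|\le C2^{-j}\}\lesssim L2^{-j}.
\]
To see this, majorize the slab by a Schwartz function of $e\cdot z$ with frequencies below $2^{j-1}$; only the $D_i^{\mu_n}$ with $i<j$ contribute. Hence the pairs in $G_j$ with $(e,e\cdot x)\in\square$ have $\PP_n$-measure $O(L2^{-j(1+t)})$. By \eqref{cells}, for $\nu\le\mu_n$,
\[
\int_{G_j}\big(|D_j^*|^2+|D_j^\nu|^2\big)(e,e\cdot x)\,d\PP_n\lesssim L2^{j(d-s-t)}.
\]
Chebyshev's inequality gives $\PP_n(G_j\setminus G_{j+1})\lesssim L^{-1}2^{j(2\eps+d-s-t)}$. So the complement of $\bigcap_jG_j$ has measure $O(1/L)$. It follows that the partial sums
\[
F_J^\nu=\sum_{j\le J}D_j^\nu(e,e\cdot x)
\]
converge in $\PP_n$-measure as $J\to\infty$, uniformly in $n$ and in $\nu\le\mu_n$.

Now consider the limit measures. For $\nu\le\mu'$, \eqref{cells} and the trivial bound give
\[
\int\|D_j^\nu(e,\cdot)\|_2^2\,d\theta(e)\lesssim\min\big(2^{j(d-s-t)}\nu(\R^d),\ 2^j\nu(\R^d)^2\big).
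\]
So for $\theta$-a.e.\ $e$ the image of $\nu$ under $z\mapsto e\cdot z$ has a density $f_e^\nu\in L^2$, and $\int\|f_e^\nu\|_2^2\,d\theta\lesssim\nu(\R^d)^{1+\eps'}$ for some $\eps'>0$.

Expand the positive number $\int\|f_e^{\mu'}\|_2^2\,d\theta$ using a fine continuous partition of unity with bounded overlap. By the last bound, the terms with intersecting supports have an arbitrarily small sum. Hence there are $\chi_1,\chi_2$ with disjoint supports such that
\[
\int\langle f_e^{\chi_1\mu'},f_e^{\chi_2\mu'}\rangle\,d\theta>0.
\]
Thus there is $a>0$ such that, for all large $J$, the open set where $\chi_1(x)F_J^{\chi_2\mu'}>a$ has $(\mu'\times\theta)$-measure greater than $a$.

For fixed $J$, $F_J^{\chi_2\mu_n}\to F_J^{\chi_2\mu'}$ uniformly, and $\PP_n\to\mu'\times\theta$ weakly. Choose $J$ large and then $n$ large. The uniform convergence in measure shows that $\chi_1(x)\lim_{J'\to\infty}F_{J'}^{\chi_2\mu_n}>0$ on a set of positive $\PP_n$-measure. The limit is zero whenever $x+e^\perp$ misses the compact set $\spt(\chi_2\mu_n)$, and this compact set does not contain $x$ when $\chi_1(x)>0$. This proves Proposition \ref{p:right}, and completes the proof of Theorem \ref{pinned}.\qed

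\begin{thebibliography}{99}
\bibitem{DIOWZ} X. Du, A. Iosevich, Y. Ou, H. Wang and R. Zhang, \emph{An improved result for Falconer's distance set problem in even dimensions}, Math. Ann. 380 (2021).
\bibitem{DORZ} X. Du, Y. Ou, K. Ren and R. Zhang, \emph{New improvement to Falconer distance set problem in higher dimensions}, arXiv:2309.04103.
\bibitem{Fal} K. Falconer, \emph{Hausdorff dimension and the exceptional set of projections}, Mathematika 29 (1982).
\bibitem{Fur} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008).
\bibitem{GIM} A. Greenleaf, A. Iosevich and S. Mkrtchyan, \emph{Existence of similar point configurations in thin subsets of $\R^d$}, Math. Z. 297 (2021).
\bibitem{HKK} V. Harangi, T. Keleti, G. Kiss, P. Maga, A. M\'ath\'e, P. Mattila and B. Strenner, \emph{How large dimension guarantees a given angle?}, Monatsh. Math. 171 (2013); arXiv:1101.1426.
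\bibitem{Hoc} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy in $\R^d$}, arXiv:1503.09043.
\bibitem{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).
\bibitem{Inami} K. Inami, J. Li, Y. Liang, B. Liu and F. Romero Acosta, \emph{On the proof of Falconer distance conjecture}, arXiv:2611.13789.
\bibitem{IMP} A. Iosevich, M. Mourgoglou and E. Palsson, \emph{On angles determined by fractal subsets of the Euclidean space}, Math. Res. Lett. 23 (2016).
\bibitem{IP} A. Iosevich and E. Palsson, \emph{An improved dimensional threshold for the angle problem}, arXiv:1807.05465.
\bibitem{Liu} B. Liu, \emph{Lebesgue measure of distance sets with regular pins and multi-scale Mizohata--Takeuchi-type estimates}, arXiv:2603.15328.
\bibitem{Mar} J. M. Marstrand, \emph{Some fundamental geometrical properties of plane sets of fractional dimensions}, Proc. London Math. Soc. 4 (1954).
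\bibitem{Mathe} A. M\'ath\'e, \emph{Sets of large dimension not containing polynomial configurations}, Adv. Math. 316 (2017); arXiv:1201.0548.
\bibitem{Mattila} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.
\bibitem{MS} P. Mattila and P. Sj\"olin, \emph{Regularity of distance measures and sets}, Math. Nachr. 204 (1999).
\bibitem{OpenAI} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint, 2026.
\bibitem{OrpSlice} T. Orponen, \emph{Slicing sets and measures, and the dimension of exceptional parameters}, J. Geom. Anal. 24 (2014).
\bibitem{OrpRad} T. Orponen, \emph{On the dimension and smoothness of radial projections}, Anal. PDE 12 (2019).
\bibitem{OSW} T. Orponen, P. Shmerkin and H. Wang, \emph{Kaufman and Falconer estimates for radial projections and a continuum version of Beck's theorem}, Geom. Funct. Anal. 34 (2024).
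\bibitem{Ren} K. Ren, \emph{Discretized radial projections in $\R^d$}, arXiv:2309.04097.
\bibitem{Shm} P. Shmerkin, \emph{A non-linear version of Bourgain's projection theorem}, J. Eur. Math. Soc. 25 (2023).
\bibitem{Wu} M. Wu, \emph{Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, preprint, 2025.
\end{thebibliography}

\end{document}
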